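\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\KT}{\mathsf{K}}
\newcommand{\cpt}{\mathfrak{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\abs}{\mathrm{abs}}

\title{On the de Rham complex of a symmetric space:\\
a short proof of the Connes-Kasparov isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
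\noindent The Connes-Kasparov isomorphism for a real reductive group $G$ has been deduced
from the classification of tempered representations, and also from Lafforgue's KK-theory for
Banach algebras. We give a proof that uses neither. By Kasparov's work, the problem is to show
that his element $\gamma$ acts as the identity on the K-theory of $C^*_r(G)$. We consider
Witten's deformation of the de Rham complex of $G/K$ with a small parameter. On that complex,
the elements of a given compact subset of $G$ become chain maps after compact perturbations
that are small for an equivalent $G$-invariant norm. A Neumann series and an explicit homotopy
then give the result.
\end{abstract}

\section{Introduction}

The reduced $C^*$-algebra $C^*_r(G)$ of a Lie group $G$ is the norm closure of the convolution
algebra $C_c(G)$ in the left regular representation $\lambda$. For reductive $G$ its spectrum
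is the tempered dual, whose description requires a large part of the representation theory of
$G$. Its K-theory has a much simpler description, in terms of a maximal compact subgroup. The
purpose of this note is to give a correspondingly simple proof of that description.

\paragraph{The Connes-Kasparov isomorphism.}
Let $G$ be a linear connected reductive group, or a connected finite cover of one. Let $K$ be a
maximal compact subgroup, and put $X=G/K$ and $n=\dim X$. Twisting the Dirac operator of $X$ by
representations of $K$ and taking equivariant indices defines the Dirac induction map
\begin{equation}\label{mu}
\mu: R(K)\longrightarrow \KT_n\big(C^*_r(G)\big),
\end{equation}
where degrees are read modulo $2$; see \cite[\S 4]{BCH}. If $X$ has no invariant spin
structure, one either replaces $G$ by a double cover, or keeps $G$ and replaces $R(K)$ by the
Grothendieck group of genuine representations of the spin double cover of $K$. What follows
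applies to both conventions.

\begin{thmA}
The map \eqref{mu} is an isomorphism, and $\KT_{n+1}\big(C^*_r(G)\big)=0$.
\end{thmA}

\paragraph{Earlier proofs.}
Kasparov \cite{Kasparov} showed that $\mu$ is injective and that its image is the range of an
explicit idempotent $\gamma_*$ on $\KT_*(C^*_r(G))$. The difficulty is surjectivity. Indeed,
Kasparov's argument applies equally to the full group $C^*$-algebra, where surjectivity fails
for noncompact groups with property (T). Two routes to Theorem A are known.

$\bullet$ The first goes through the tempered dual. Wassermann \cite{Wassermann} outlined a
computation of both sides of \eqref{mu}, and Clare, Higson, Song and Tang \cite{CHST,CHS} gave
a full account. Afgoustidis \cite{Afgoustidis}, extending Higson's work on complex groups
\cite{Higson}, compared $G$ with its Cartan motion group by means of the Mackey bijection.
Bradd, Higson and Yuncken \cite{BHY} reorganized this comparison around a theorem of Vogan on
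lowest $K$-types. All these proofs rest on the work of Harish-Chandra and on that of Knapp,
Stein, Zuckerman or Vogan.

$\bullet$ The second is due to Lafforgue \cite{Lafforgue} (see also \cite{LafforgueICM,Skandalis}),
who starts from Kasparov's theorem and proves that $\gamma_*$ is the identity. He constructs an
equivariant KK-theory for Banach algebras, with descent maps and an action on K-theory. In that
theory he joins $1$ to $\gamma$, starting from Sobolev $L^\infty$ norms on differential forms,
introducing exponential weights, and deforming through $L^p$ norms to Hilbert norms. Finally he
builds a Banach variant of the Schwartz algebra that is stable under holomorphic functional
calculus in $C^*_r(G)$.

\paragraph{A change of norm.}
We also start from Kasparov's theorem. The element $\gamma-1$ is carried by an acyclic complex
of Hilbert spaces $(H,\partial)$, namely the augmented de Rham complex of $X$ conjugated by a
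Gaussian $e^{-\eps r^2/2}$. If the action of $G$ commuted with $\partial$, this complex would
act as zero on K-theory. In the supremum norm, the commutators of $\partial$ with elements of
$G$ have size $\eps$, while integration along geodesics gives a contraction of the complex of
size $\eps^{-1/2}$. The action of $G$ can therefore be made to commute with $\partial$ by
corrections of size $\eps^{1/2}$.

These corrections need not be small for the Hilbert norm. But they are compact, and this allows
us to transfer the supremum estimate to an \emph{equivalent $G$-invariant norm on $H$}. An
equivalent norm is all that one needs to prove that an operator is invertible. As a result the
argument takes place on a single Hilbert space, and only the K-theory of $C^*$-algebras is
involved. No Banach KK-theory, $L^p$ elliptic theory or Schwartz algebra is needed, and the only
input from harmonic analysis is the classical estimate for the spherical function $\Xi$.

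\paragraph{Sources of the argument.}
The closest earlier work is Lafforgue's, and two of his ideas are essential here: to estimate
the Poincar\'e homotopy in supremum norms, and to control the absolute values of convolution
kernels by means of $\Xi$. The second goes back to Herz \cite{Herz}, and Lemma \ref{powers} is a
form of the usual spectral radius argument for groups with rapid decay. Small parameters are
used to make a Bott-Dirac operator almost equivariant by Higson and Kasparov \cite{HK}.
Averaging the Poincar\'e homotopy over its base point is a familiar device in analysis
\cite{IL}, and the norm in Lemma \ref{renorm} is built from Peetre's $K$-functional \cite{BL}.
What appears to be new is the replacement of Lafforgue's homotopy by a single correction of the
group action, together with the renorming that makes this correction small.

\paragraph{Contents of this note.}
Section \ref{background} recalls Kasparov's theorem and prepares representatives for K-theory
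classes. Section \ref{complex} constructs the corrections and the norm. Section \ref{action}
deduces Theorem A. The method says nothing about the finer structure of $C^*_r(G)$, which the
representation-theoretic proofs also describe.

\section{Background and notation}\label{background}

\subsection{The symmetric space}

We may assume $n\geq1$. Give $X$ an invariant metric that makes it a symmetric space, with
sectional curvature in $[-\kappa^2,0]$. Let $o$ be the base point, and set $r(x)=\dist(o,x)$
and $\ell(g)=r(go)$. For $x,y\in X$ and $0\le s\le1$, put
\[
c_{y,s}(x)=\exp_y\big(s\exp_y^{-1}x\big)=c_{x,1-s}(y).
\]
The Jacobi equation on $X$ has constant coefficients in a parallel frame. Solving it gives the
following standard facts, in which $a$ stands for various numbers in $[0,\kappa\dist(x,y)]$.

\begin{enumerate}[(G1)]
\item The differential of $\exp_y$ at $\exp_y^{-1}x$ has singular values $\sinh(a)/a$. Hence
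the volume of balls grows at most exponentially, and $\exp_y^{-1}$ is $1$-Lipschitz. Since the
gradient of $r^2/2$ at $x$ is $-\exp_x^{-1}o$, it follows that
$|d(r^2/2)-g\cdot d(r^2/2)|\le\ell(g)$ at every point.
\item For $s>0$ the map $c_{y,s}$ is a diffeomorphism. Its differential at $x$ has singular
values $\sinh(sa)/\sinh(a)$. It therefore has norm at most $1$, and Jacobian at least
$s^ne^{-n\kappa(1-s)\dist(x,y)}$.
\item The Hessian of $\dist(y,\cdot)^2/2$ at $x$ has eigenvalues $a\coth a$. In particular
$r^2/2$ is convex, and its Hessian has norm at most $1+\kappa r$.
\end{enumerate}

\subsection{Kasparov's element $\gamma$}

Let $L^2\Omega$ be the space of square-integrable complex differential forms on $X$, graded by
parity, and let $\Omega_c$ be the subspace of smooth compactly supported forms. Let $C_\tau(X)$
be the algebra of continuous sections vanishing at infinity of the complex Clifford bundle of
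$T^*X$. It acts on $L^2\Omega$ through $\mathrm{cl}(\xi)=\xi\wedge{}+\iota_\xi$. For
$0<\eps\le1$, set
\[
f=\eps r^2/2,\qquad d_f=e^{-f}d\,e^{f}=d+df\wedge{}.
\]
The Dirac element $\alpha\in KK^G(C_\tau(X),\C)$ is defined by the operator $D_0=d+d^*$. The
dual Dirac element $\beta\in KK^G(\C,C_\tau(X))$ is defined by the multiplier $\mathrm{cl}(df)$,
and does not depend on $\eps$. Their product $\gamma=\beta\otimes_{C_\tau(X)}\alpha$ lies in
$KK^G(\C,\C)$. By descent, every element $x$ of $KK^G(\C,\C)$ induces an endomorphism $x_*$ of
$\KT_*(C^*_r(G))=\KT_0\oplus\KT_1$, and $1_*$ is the identity.

\begin{thm}[Kasparov \cite{Kasparov}; see {\cite[\S1.4 and \S2.1]{LafforgueICM}}]\label{kasparov}
The map $\mu$ is injective, and its image is the range of the endomorphism $\gamma_*$ of
$\KT_*(C^*_r(G))$.
\end{thm}

We shall use the well-known description of $\gamma$ by a Witten deformation. We recall the
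verification, since it matters that $\eps$ can be arbitrarily small.

\begin{lemma}\label{witten}
For every $\eps\in(0,1]$, the operator $D_f=d_f+d_f^*$ is essentially self-adjoint on $\Omega_c$
and has compact resolvent. The pair $\big(L^2\Omega,\,D_f(1+D_f^2)^{-1/2}\big)$ represents $\gamma$.
\end{lemma}

\begin{proof}
We have $D_f=D_0+\mathrm{cl}(df)$, and essential self-adjointness follows from the completeness
of $X$ \cite{Chernoff}. The anticommutator of $D_0$ and $\mathrm{cl}(df)$ is the bundle map
$\sum_i(e_i\wedge{}-\iota_{e_i})\,\mathrm{cl}(\nabla_{e_i}df)$, where $(e_i)$ is an orthonormal
frame. By (G3) its norm is at most $n\eps(1+\kappa r)$. As $|df|=\eps r$, we get
\[
2\operatorname{Re}\langle D_f\omega,\mathrm{cl}(df)\omega\rangle\ \ge\
\|\eps r\omega\|_2^2-C_\eps\|\omega\|_2^2\qquad(\omega\in\Omega_c).
\]
So $\dom D_f\subset\dom\mathrm{cl}(df)$, and $D_f$ has compact resolvent by Rellich's lemma. By
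(G1), $g\mapsto g\cdot D_f-D_f$ is a norm-continuous family of bounded operators, so $D_f$
defines an unbounded equivariant cycle. Kucerovsky's criterion \cite[Theorem 13]{Kucerovsky}
says that this cycle represents $\beta\otimes\alpha$ under three conditions: the above domain
inclusion, a lower bound $-C\|\omega\|_2^2$ for the left-hand side above, and the boundedness of
$D_fb-(-1)^{\deg b}bD_0$ and of its adjoint for a dense set of homogeneous $b\in C_\tau(X)$. The
last condition holds for all smooth compactly supported $b$.
\end{proof}

\subsection{Absolute values of convolution kernels}

To treat both K-theory groups at once, we work with $B=C(S^1)\otimes C^*_r(G)$. The Bott
isomorphism
\begin{equation}\label{bott}
\KT_1(B)\cong \KT_1(C^*_r(G))\oplus \KT_0(C^*_r(G))
\end{equation}
is compatible with the action of $KK^G(\C,\C)$. For $m\geq1$, let
$\mathcal A_m=M_m(C_c(S^1\times G))$, with convolution in the $G$ variable. This is a dense
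$*$-subalgebra of $M_m(B)$, whose $C^*$-norm we denote by $\|\cdot\|$. For $w\in\mathcal A_m$
and $z\in S^1$, put
\[
|w|_z(g)=\sum_{i,j}|w_{ij}(z,g)|,\qquad
\|w\|_{\abs}=\sup_{z\in S^1}\big\|\lambda(|w|_z)\big\|.
\]
Note that $|ww'|_z\le|w|_z*|w'|_z$.

Harish-Chandra's function $\Xi$ is positive and $K$-bi-invariant, and there are constants
$C,\nu$ such that
\begin{equation}\label{xi}
\Xi(g^{-1})=\Xi(g),\qquad \int_K\Xi(gkg')\,dk=\Xi(g)\Xi(g'),\qquad
\int_{\ell\le L}\Xi^2\le C(1+L)^{2\nu}\quad(L\geq0).
\end{equation}
The last inequality follows from the estimate $\Xi(\exp Y)\le Ce^{-\rho(Y)}(1+|Y|)^{\nu'}$ on
the positive Weyl chamber, since the Haar measure in polar coordinates has density at most
$Ce^{2\rho(Y)}$; see \cite[Chapters V and VII]{Knapp}. As $\Xi$ is a function on $X$, passing
to a finite cover of $G$ changes nothing.

\begin{lemma}\label{powers}
If $w\in\mathcal A_m$ and $\|w\|<1$, then $\|w^j\|_{\abs}\to0$ as $j\to\infty$.
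\end{lemma}

\begin{proof}
Choose a $K$-bi-invariant $\psi_0\in C_c(G)$ with $\psi_0\ge|w|_z$ for all $z$, and let $L$ be a
bound for $\ell$ on its support. The function $\psi=\psi_0*|w^j|_z*\psi_0$ is $K$-bi-invariant,
dominates $|w^{j+2}|_z$, and is supported in $\{\ell\le(j+2)L\}$. The columns of $w^j$ are the
images of those of $w$ under the operator $w^{j-1}$. Hence $\|\psi\|_2\le C'\|w\|^{j-1}$, with
$C'$ independent of $j$ and $z$.

By \eqref{xi}, the positive function $\Xi$ is an eigenfunction of convolution by $\psi$ and of
its transpose, with eigenvalue $\int\psi\,\Xi$. Schur's test and the Cauchy-Schwarz inequality
give
\[
\big\|\lambda(|w^{j+2}|_z)\big\|\le\|\lambda(\psi)\|\le\int_G\psi\,\Xi
\le C''\,\|w\|^{j-1}\big(1+(j+2)L\big)^{\nu}.\qedhere
\]
\end{proof}

\begin{cor}\label{inverse}
Every class in $\KT_1(B)$ is represented by an invertible element $u\in1+\mathcal A_m$, for some
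$m$, for which there is $v\in1+\mathcal A_m$ with $\|uv-1\|_{\abs}\le\frac12$ and
$\|vu-1\|_{\abs}\le\frac12$.
\end{cor}

\begin{proof}
Approximating a unitary representative, we find $u\in 1+\mathcal A_m$ in the given class such
that $w=1-uu^*$ and $w'=1-u^*u$ have norm less than $1$. Put $v=u^*(1+w+\dots+w^{j-1})$. Then
$uv=1-w^j$, and $vu=1-(w')^j$ because $u^*w=w'u^*$. Take $j$ large and apply Lemma \ref{powers}.
\end{proof}

\section{The augmented de Rham complex}\label{complex}

Fix $\eps\in(0,1]$. Let $H=\C\oplus L^2\Omega$, with $\C$ placed in degree $-1$, and let $\pi$
be the natural unitary representation of $G$ on $H$, which is trivial on $\C$. Besides the
Hilbert norm $\|\cdot\|_2$, we use the $G$-invariant quantity
\[
\|(t,\omega)\|_\infty=\max\big(|t|,\ \operatorname{ess\,sup}|\omega|\big)\in[0,\infty].
\]
Let $\partial$ be the closure of the operator
\[
(t,\omega)\longmapsto\big(0,\ t\sqrt\eps\,e^{-f}+d_f\omega\big)
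\]
defined on $\C\oplus\Omega_c$; the Gaussian $e^{-f}$ is square-integrable by (G1). If $\omega$
is smooth and both $\omega$ and $d_f\omega$ are square-integrable, then
$(t,\omega)\in\dom\partial$ and the same formula holds. To see this, multiply $\omega$ by the
cut-offs $\chi(r/j)$, where $\chi$ is smooth, compactly supported and equal to $1$ near $0$. In
particular $\partial$ maps $\C\oplus\Omega_c$, and hence all of its domain, into the closed
subspace $Z=\ker\partial$.

\subsection{A compact contraction}

\begin{prop}\label{contraction}
There is an operator $h$ of degree $-1$ on $H$ such that
\begin{enumerate}[(i)]
\item $\|h\xi\|_\infty\le4\eps^{-1/2}\|\xi\|_\infty$ for all $\xi\in H$;
\item $h$ is compact;
\item $h$ preserves $\dom\partial$, and $\partial h+h\partial=1$ on $\dom\partial$.
\end{enumerate}
\end{prop}

\begin{proof}
For a form $\omega$ of degree $p\ge1$, define
\[
(I_{y,s}\omega)_x(v_1,\dots,v_{p-1})=
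\omega_{c_{y,s}(x)}\Big(\tfrac{d}{ds}c_{y,s}(x),\ dc_{y,s}(v_1),\dots,dc_{y,s}(v_{p-1})\Big),
\]
and let $I_{y,s}$ vanish on functions. Write $\omega_0$ for the component of degree $0$ of a
form $\omega$. For smooth $\omega$, the homotopy formula of the Poincar\'e lemma reads
\begin{equation}\label{poincare}
d\int_0^1I_{y,s}\omega\,ds+\int_0^1I_{y,s}\,d\omega\,ds=\omega-\omega_0(y).
\end{equation}
Fix a smooth function $\theta\ge0$ of integral $1$, supported in $\{r\le1\}$, and set
\[
h_s\omega=e^{-f}\int_X\theta(y)\,I_{y,s}(e^f\omega)\,dy,\qquad
h(t,\omega)=\Big(\eps^{-1/2}\int_X\theta\,e^f\omega_0\,,\ \int_0^1h_s\omega\,ds\Big).
\]
By (G2), $|I_{y,s}\omega|(x)\le\dist(x,y)\,|\omega|(c_{y,s}(x))$. For $y$ in the support of
$\theta$ we have $\dist(x,y)\le1+r(x)$, and the convexity of $f$ gives
$f(c_{y,s}(x))\le\frac12+sf(x)$. Thus
\begin{equation}\label{kernel}
h_s\omega(x)=\int_X\theta(y)\,A_s(x,y)\,\omega(c_{y,s}(x))\,dy,\qquad
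\|A_s(x,y)\|\le b_s(x):=e^{1/2}(1+r(x))\,e^{-(1-s)f(x)},
\end{equation}
where $A_s(x,y)$ is a linear map between fibres of the exterior algebra bundle.

(i) The first component of $h(t,\omega)$ is at most $e^{1/2}\eps^{-1/2}\sup|\omega|$ in modulus.
For the second, use \eqref{kernel} and
\[
\int_0^1b_s\,ds\le e^{1/2}(1+r)\min\Big(1,\frac2{\eps r^2}\Big)
\le e^{1/2}\big(1+\sqrt{2/\eps}\big)\le4\eps^{-1/2}.
\]

(ii) The first component of $h$ has rank one. Suppose $\frac12\le s<1$. For fixed $y$, change
variables from $x$ to $c_{y,s}(x)$. By (G2) the Jacobian is at least
$2^{-n}e^{-n\kappa(1-s)(1+r(x))}$. So the operator norm of $h_s$ on $L^2\Omega$ satisfies
\[
\|h_s\|\le 2^{n/2}e^{1/2}\,\sup_{r\ge0}\ (1+r)\exp\Big(-\tfrac{1-s}2\big(\eps r^2-n\kappa(1+r)\big)\Big)
\le C_\eps(1-s)^{-1/2}.
\]
Hence $\int_{s_0}^1h_s\,ds$ is bounded, and tends to $0$ in norm as $s_0\to1$.

Now suppose $0\le s\le s_0<1$. For fixed $x$, change variables in \eqref{kernel} from $y$ to
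$c_{x,1-s}(y)$. By (G2) the Jacobian is at least $(1-s_0)^ne^{-n\kappa(1+r(x))}$ on the support
of $\theta$. This exhibits $h_s$ as an integral operator with
\[
\|h_s\|_{\mathrm{HS}}^2\le 2^n(1-s_0)^{-n}\,\|\theta\|_2^2\int_Xb_{s_0}(x)^2\,e^{n\kappa(1+r(x))}\,dx .
\]
The integral is finite, since $b_{s_0}$ has Gaussian decay and volume grows at most
exponentially. So $\int_0^{s_0}h_s\,ds$ is a Hilbert-Schmidt operator, and $h$ is compact.

(iii) Let $\xi=(t,\omega)\in\C\oplus\Omega_c$. The form $\omega'=\int_0^1h_s\omega\,ds$ is smooth
and square-integrable. Applying \eqref{poincare} to $e^f\omega$ and averaging over $y$, we get
\[
e^{-f}\int_X\theta\,e^f\omega_0\ +\ d_f\omega'\ +\ \int_0^1h_sd_f\omega\,ds\ =\ \omega .
\]
So $d_f\omega'$ is square-integrable, and $h\xi\in\dom\partial$. The first two terms are the
form component of $\partial h\xi$, and $h\partial\xi=(t,\int_0^1h_sd_f\omega\,ds)$. Therefore
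$\partial h\xi+h\partial\xi=\xi$. This extends to $\dom\partial$ because $h$ is bounded and
$\partial$ is closed.
\end{proof}

\subsection{A cycle for $\gamma-1$}

By Proposition \ref{contraction}, $\partial$ maps $Z^\perp\cap\dom\partial$ bijectively onto
$Z$, and the inverse is $h$ followed by the projection onto $Z^\perp$. This inverse is compact
and injective, with dense range in $Z^\perp$. Its polar decomposition is thus $JT$, where
$J:Z\to Z^\perp$ is an odd unitary and $T$ is an even, positive, injective, compact operator on
$Z$. Use $J$ to identify $H=Z\oplus Z^\perp$ with $Z\oplus Z$, the second summand having the
opposite grading. Then
\begin{equation}\label{blocks}
\partial=\begin{pmatrix}0&T^{-1}\\0&0\end{pmatrix},\qquad\text{and we put}\qquad
F=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}

\begin{lemma}\label{cycle}
The triple $(H,\pi,F)$ represents $\gamma-1$ in $KK^G(\C,\C)$.
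\end{lemma}

\begin{proof}
By \eqref{blocks}, $\partial+\partial^*$ is self-adjoint with compact inverse, and $F$ is its
sign. On $\C\oplus\Omega_c$ it differs from the essentially self-adjoint operator $0\oplus D_f$
by a bounded operator of rank two. So $F$ is a compact perturbation of
$0\oplus D_f(1+D_f^2)^{-1/2}$. The odd summand $\C$ contributes $-1$, and the other summand
contributes $\gamma$ by Lemma \ref{witten}.
\end{proof}

\subsection{Correcting the action of $G$}

\begin{lemma}\label{correction}
There is a norm-continuous family $(k_g)_{g\in G}$ of even compact operators on $H$ such that
\begin{enumerate}[(i)]
\item $\|k_g\xi\|_\infty\le8\sqrt\eps\,\ell(g)\,\|\xi\|_\infty$ for all $\xi\in H$;
\item in the decomposition \eqref{blocks},
$(1-k_g)\pi(g)=\begin{pmatrix}P_g&Q_g\\0&R_g\end{pmatrix}$ with $TP_g=R_gT$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the $G$-invariant core $\C\oplus\Omega_c$, the difference
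$E_g=\partial-\pi(g)\partial\pi(g)^{-1}$ is given by
\[
E_g(t,\omega)=\Big(0,\ t\sqrt\eps\,\big(e^{-f}-g\cdot e^{-f}\big)+(df-g\cdot df)\wedge\omega\Big).
\]
By (G1), $E_g$ is bounded on $H$ and norm-continuous in $g$. In particular $\pi(g)$ preserves
$\dom\partial$. Again by (G1), $|df-g\cdot df|\le\eps\ell(g)$. The function
$r\mapsto e^{-\eps r^2/2}$ is $\sqrt\eps$-Lipschitz, so
$|e^{-f}-g\cdot e^{-f}|\le\sqrt\eps\,\ell(g)$. Hence
$\|E_g\xi\|_\infty\le2\eps\ell(g)\|\xi\|_\infty$.

Set $k_g=hE_g$. Compactness and (i) follow from Proposition \ref{contraction}. On
$\dom\partial$, the operator $\pi'(g)=(1-k_g)\pi(g)$ equals
\[
\pi(g)-h\partial\pi(g)+h\pi(g)\partial=\partial h\pi(g)+h\pi(g)\partial .
\]
It therefore preserves $\dom\partial$, and
$\partial\pi'(g)=\partial h\pi(g)\partial=\pi'(g)\partial$ there. In particular $\pi'(g)$
preserves $Z$, which gives the triangular form. Applying the commutation relation to the vector
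$(0,T\zeta)$, for $\zeta\in Z$, gives $T^{-1}R_gT\zeta=P_g\zeta$.
\end{proof}

\subsection{An equivalent invariant norm}

We now convert the supremum estimate of Lemma \ref{correction} into an estimate on all of $H$.

\begin{lemma}\label{renorm}
Let $a>0$, and let $\mathcal S$ be a norm-compact set of compact operators on $H$ such that
$\|k\xi\|_\infty\le a\|\xi\|_\infty$ for all $k\in\mathcal S$ and $\xi\in H$. Then there is a
$G$-invariant norm $N$ on $H$, equivalent to $\|\cdot\|_2$, such that $N(k\xi)\le3aN(\xi)$ for
all $k\in\mathcal S$ and $\xi\in H$.
\end{lemma}

\begin{proof}
By compactness, there is an orthogonal projection $\Pi$ onto a finite-dimensional subspace of
$\C\oplus\Omega_c$ such that $\|k-\Pi k\Pi\|\le a$ for all $k\in\mathcal S$. Write
$k_0=\Pi k\Pi$ and $k_1=k-k_0$. The range of $\Pi$ has a basis of bounded integrable vectors. So
there is $M\ge1$ such that, for all $k\in\mathcal S$ and $\xi\in H$,
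\[
\|k_0\xi\|_\infty\le Ma\|\xi\|_2,\qquad
\|k_0\xi\|_2\le Ma\min\big(\|\xi\|_\infty,\|\xi\|_2\big).
\]
Define
\[
N_0(\xi)=\inf\big\{\|\xi'\|_\infty+M\|\xi''\|_2\ :\ \xi',\xi''\in H,\ \xi=\xi'+\xi''\big\},
\qquad N(\xi)=N_0(\xi)+M^{-1}\|\xi\|_2 .
\]
Then $N$ is a $G$-invariant norm, and $M^{-1}\|\xi\|_2\le N(\xi)\le(M+1)\|\xi\|_2$. Suppose
$\xi=\xi'+\xi''$. The decompositions $k\xi=(k\xi'+k_0\xi'')+k_1\xi''$ and
$k\xi=k_0\xi'+k_0\xi''+k_1\xi$ give, respectively,
\[
N_0(k\xi)\le a\|\xi'\|_\infty+2aM\|\xi''\|_2,\qquad
M^{-1}\|k\xi\|_2\le a\|\xi'\|_\infty+a\|\xi''\|_2+aM^{-1}\|\xi\|_2 .
\]
Add these inequalities and take the infimum over all decompositions of $\xi$.
\end{proof}

\begin{prop}\label{small}
Let $S\subset G$ be compact and let $\eta>0$. For $\eps$ small enough, there is a $G$-invariant
norm $N$ on $H$, equivalent to $\|\cdot\|_2$, for which every $k_g$ with $g\in S$ has operator
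norm at most $\eta$.
\end{prop}

\begin{proof}
Suppose $24\sqrt\eps\,\ell(g)\le\eta$ for all $g\in S$. By Lemma \ref{correction}(i), Lemma
\ref{renorm} applies to $\{k_g:g\in S\}$ with $a=\eta/3$.
\end{proof}

\section{The action of $\gamma$ on K-theory}\label{action}

Fix a class in $\KT_1(B)$, and choose $u=1+w_1$ and $v=1+w_2$ for it as in Corollary
\ref{inverse}. Let $S\subset G$ be compact, with $w_1$ and $w_2$ supported in $S^1\times S$. Put
\[
C=1+\|w_1\|_{\abs}+\|w_2\|_{\abs},\qquad \eta=\frac1{8C^2}.
\]
Now choose $\eps$ and $N$ as in Proposition \ref{small}. This fixes $H$, $F$, $T$ and the
operators $k_g$.

\subsection{The index of an invertible operator}

Let $\mathcal H=L^2(S^1\times G;H^m)$. The algebra $\mathcal J=\cpt(H)\otimes M_m(B)$, where
$\cpt$ denotes the compact operators, acts faithfully and nondegenerately on $\mathcal H$. Its
multiplier algebra $\mathcal M$ is thus a $C^*$-algebra of operators on $\mathcal H$. We keep
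the names $F$ and $T$ for $F\otimes1$ and $T\otimes1$. For $w\in\mathcal A_m$ and a strongly
continuous family $\sigma=(\sigma(g))_{g\in G}$ of bounded operators on $H$, define an operator
$\sigma[w]$ on $\mathcal H$ by
\[
\big(\sigma[w]\,\xi\big)(z,g')=\int_G\big(\sigma(g)\otimes w(z,g)\big)\,\xi(z,g^{-1}g')\,dg .
\]
If $\sigma$ is a norm-continuous family of compact operators, then $\sigma[w]\in\mathcal J$. The
map $w\mapsto\pi[w]$ extends to a $*$-homomorphism $M_m(B)\to\mathcal M$, which commutes with
$F$ modulo $\mathcal J$. This is the Kasparov module obtained from $(H,\pi,F)$ by descent.

Suppose $W\in\mathcal M$ is even and invertible, with $FW-WF\in\mathcal J$. Then $WFW^{-1}F$ is
an even invertible element of $1+\mathcal J$. Its restriction to the even part of $\mathcal H$
defines a class
\[
\ind(W)\in\KT_1\big(\cpt(H^{\mathrm{even}})\otimes M_m(B)\big)=\KT_1(B).
\]
This class is constant along norm-continuous paths of such operators, and it vanishes if $W$
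commutes with $F$. A Kasparov module with $F=F^*=F^{-1}$ acts on K-theory through the
associated quasihomomorphism \cite[\S17.6]{Blackadar}. By Lemma \ref{cycle}, this means that
\begin{equation}\label{pairing}
(\gamma-1)_*[u]=\ind(U_0),\qquad\text{where }U_0=1+\pi[w_1].
\end{equation}

\subsection{Deformation to a chain map}

Write $k\pi$ for the norm-continuous family of compact operators $k_g\pi(g)$. For $0\le s\le1$,
set
\[
U_s=1+\pi[w_1]-s\,(k\pi)[w_1],\qquad V_s=1+\pi[w_2]-s\,(k\pi)[w_2].
\]
Each $U_s$ is even and belongs to $U_0+\mathcal J$. By Lemma \ref{correction}(ii), $U_1$ and
$V_1$ preserve the closed subspace $\mathcal Z=L^2(S^1\times G;Z^m)$, and
\begin{equation}\label{triangular}
U_1=\begin{pmatrix}P&Q\\0&R\end{pmatrix}\quad\text{with}\quad TP=RT .
\end{equation}

\begin{lemma}\label{invertible}
The operators $U_s$ $(0\le s\le1)$, $P$ and $R$ are invertible.
\end{lemma}

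\begin{proof}
Extend $N$ to $H^m$ by summing over the coordinates, and give $\mathcal H$ the equivalent norm
$\xi\mapsto\|N\circ\xi\|_{L^2(S^1\times G)}$. Write $\|\cdot\|_N$ for the corresponding operator
norm. Suppose that $\sigma(g)$ has norm at most $a$ with respect to $N$ whenever
$w(\cdot,g)\neq0$. Then for almost every $z$ we have the pointwise inequality
\[
N\big((\sigma[w]\xi)(z,\cdot)\big)\le a\,|w|_z*N\big(\xi(z,\cdot)\big),
\qquad\text{whence}\qquad\|\sigma[w]\|_N\le a\|w\|_{\abs}.
\]
The operators $\pi(g)$ are isometries for $N$, and $k_g$ has norm at most $\eta$ for $g\in S$.
So $U_0$ and $V_0$ have norm at most $C$, while $U_s-U_0$ and $V_s-V_0$ have norm at most
$\eta C$. Moreover $U_0V_0-1=\pi[uv-1]$ has norm at most $\frac12$. Therefore
\[
\|U_sV_s-1\|_N\le\tfrac12+(2\eta+\eta^2)C^2\le\tfrac78,
\]
and the same bound holds for $V_sU_s-1$. By the Neumann series, $U_sV_s$ and $V_sU_s$ are
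invertible, hence so is $U_s$. For $s=1$ the same series invert the restrictions of these two
products to $\mathcal Z$, so $P$ is invertible. Since $U_1$ and $P$ are invertible, so is $R$.
\end{proof}

An element of the $C^*$-algebra $\mathcal M$ that is invertible on $\mathcal H$ is invertible in
$\mathcal M$. It follows that $\ind(U_0)=\ind(U_1)$.

\begin{lemma}\label{vanishing}
We have $\ind(U_1)=0$.
\end{lemma}

\begin{proof}
Since $U_1$ commutes with $F$ modulo $\mathcal J$, formulas \eqref{blocks} and
\eqref{triangular} show that $Q$ and $R-P$ belong to $\cpt(Z)\otimes M_m(B)$. Scaling $Q$ down
to $0$ joins $U_1$ to $\operatorname{diag}(P,R)$ through even invertible elements of
$U_1+\mathcal J$. For $0<s<\infty$, the relation $TP=RT$ gives
\[
R_s:=(T+s)^{-1}R\,(T+s)=P+s(T+s)^{-1}(R-P).
\]
The first expression shows that $R_s$ is invertible, and the second shows that
$\operatorname{diag}(P,R_s)\in U_1+\mathcal J$. As $s\to\infty$, $R_s$ tends to $R$ in norm. As
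$s\to0$, the contractions $s(T+s)^{-1}$ tend strongly to $0$ on $Z$, because $T$ is injective.
Since $R-P\in\cpt(Z)\otimes M_m(B)$, it follows that $R_s$ tends to $P$ in norm. We have thus
joined $U_1$ to $\operatorname{diag}(P,P)$, which commutes with $F$.
\end{proof}

\subsection{Proof of Theorem A}

By \eqref{pairing} and Lemmas \ref{invertible} and \ref{vanishing}, $(\gamma-1)_*[u]=0$. The
class $[u]\in\KT_1(B)$ was arbitrary, so \eqref{bott} shows that $\gamma_*$ is the identity on
both $\KT_0(C^*_r(G))$ and $\KT_1(C^*_r(G))$. By Theorem \ref{kasparov}, $\mu$ is injective and
its image is the whole of $\KT_*(C^*_r(G))$. As that image lies in degree $n$, the map
\eqref{mu} is an isomorphism and the group in degree $n+1$ vanishes. \qed

Connes and Higson showed that Theorem A is equivalent to the constancy of K-theory along the
deformation of $G$ to its Cartan motion group \cite[\S II.10]{Connes}. The theorem therefore
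also holds in that form, which is the one established in \cite{Afgoustidis}.

\end{document}
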